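\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{problem*}{Problem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\End}{End}

\begin{document}
\title[Whitney fibering for morphisms]{Whitney Fibering for Morphisms and a Lipschitz Second Isotopy Lemma}
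\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Whitney's fibering conjecture for real and complex projective morphisms, together with a Lipschitz form of Thom's second isotopy lemma. After a blowing-up of its target, every such morphism is trivial along the strata of an algebraic stratification. The trivializations have analytic leaves and are bi-Lipschitz on the fibers, with one constant for all nearby fibers, singular or not. The blowing-up is needed even for Thom maps, and the Lipschitz estimate cannot be extended to points of different fibers.

As an application, polynomial function germs of bounded degree have finitely many types under right equivalence that is uniformly bi-Lipschitz on the levels. We also show that the monodromy of a projective degeneration can be realized with bounded Lipschitz constants.
\end{abstract}

\maketitle
\tableofcontents

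\part*{Introduction and statement of results.}

Whitney \cite{whitney} conjectured in 1965 that an analytic set can be stratified so that a neighborhood of each point is a product along the stratum, with analytic leaves. The conjecture was proven by Hardt and Sullivan \cite{HS}. Parusi\'nski and P\u aunescu \cite{PP} obtained a much stronger, arc-wise analytic, form of it in the local analytic and global algebraic cases. In another direction, Mostowski \cite{mostowski} constructed stratifications with bi-Lipschitz trivializations.

These theorems refine Thom's first isotopy lemma, which concerns sets. His second isotopy lemma \cite{thom69,mather} concerns maps. It raises the following problem.

\begin{problem*}
Can a morphism $f:X\to Y$ be trivialized along strata by homeomorphisms of $X$ and $Y$ that commute with $f$, have analytic leaves, and preserve the metric structure up to bounded distortion?
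\end{problem*}

\subsection{Two obstructions}
As it stands, the answer is negative for two reasons. First, polynomial maps have continuous topological moduli, as shown by Thom \cite{thom62} and Nakai \cite{nakai}. Sabbah \cite{sabbah} proved that this obstruction disappears after a modification of the target: a proper complex analytic morphism then becomes a Thom map.

Second, Henry and Parusi\'nski \cite{HP} found that bi-Lipschitz right equivalence has continuous moduli, already in the family $x^3-3t^2xy^4+2y^6$. Here the target is a nonsingular curve and cannot be modified. So Mostowski's theorem has no literal analog for maps.

We show that nothing else stands in the way. If one blows up the target and measures distances only between points of the same fiber, the answer is positive for every projective morphism.

\subsection{Statement of main results}
Fix an embedding $X\subset\proj^n$. The fibers of $f$, and of any base change of $f$, carry the distance induced from $\proj^n$.

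\begin{thm*}[Theorem \ref{fibering}]
Let $f:X\to Y$ be a morphism of real or complex projective varieties, with $Y$ irreducible. There is a blowing-up $\sigma:Y'\to Y$ such that $f':X\times_YY'\to Y'$ admits algebraic stratifications with the following property. At each point, $f'$ is trivialized along the strata by Whitney fibrations of its source and its target. The fibration of the target is bi-Lipschitz, and that of the source is bi-Lipschitz on the fibers, with a constant independent of the fiber.
\end{thm*}

We do not assume that $f$ is flat or dominant, and $X\times_YY'$ is the full fiber product. If $Y$ is normal, $\sigma$ is an isomorphism outside a set of codimension two. For families of morphisms the trivialization is global.

\begin{thm*}[Theorem \ref{generic}]
An algebraic family of projective morphisms $X_t\to Y_t$, $t\in T$, becomes locally trivial over a Zariski open dense subset of $T$ after a blowing-up of the total target. The trivializations are analytic in $t$. On every fiber over $Y'_{t_0}$ they change distances by a factor at most $1+C|t-t_0|$, where $C$ does not depend on the fiber.
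\end{thm*}

For functions no blowing-up is needed. We obtain a sharpening of Fukuda's topological finiteness theorem \cite{fukuda}, for germs. It shows that the moduli of \cite{HP} come entirely from comparing different levels.

\begin{thm*}[Theorem \ref{functions}]
The germs $(\K^n,0)\to(\K,0)$ of polynomials of degree at most $d$ fall into finitely many classes for the following relation: $g=f\circ h$ for a homeomorphism germ $h$ of $(\K^n,0)$, and there is $C$ such that
\[
C^{-1}|x-x'|\le|h(x)-h(x')|\le C|x-x'|\qquad\text{whenever } g(x)=g(x').
\]
\end{thm*}

\subsection{Earlier work on Lipschitz geometry of fibers}
Valette \cite{valette} proved a bi-Lipschitz version of Hardt's triviality theorem. It gives homeomorphisms that are bi-Lipschitz on each fiber, over each piece of a partition of the base, with constants that may depend on the fiber. Halupczok and Yin \cite{HY} constructed Lipschitz stratifications of the fibers of a definable family with uniform constants. Gaffney \cite{gaffney} introduced an infinitesimal fiberwise Lipschitz condition for families of functions with isolated singularities and showed that it is generic. To trivialize a morphism one needs uniform constants together with continuity across the special fibers. To our knowledge this combination is new, and so are analytic leaves for general morphisms with a target of dimension greater than one.

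\subsection{Method of proof}
The central result is Theorem \ref{lifting}, which lifts a family of algebraic discs in the target to a holomorphic motion of the fibers. We move one skeleton after another, by projecting orthogonally and then extending. For vector fields this scheme is due to Mostowski \cite{mostowski}, see also \cite{parusinski}. We apply it to the leaves themselves, so that nothing is integrated and analyticity is not lost.

All leaves are kept algebraic of bounded degree. On such a leaf, a polynomial without zeros has almost constant value, so metric estimates follow from conditions of incidence. These conditions are secured by successive discriminants, as in the Zariski equisingularity used in \cite{PP}. The blowing-up serves only to flatten the skeleta. This use of flattening follows Sabbah, who applied it to relative conormal spaces.

\subsection{Scope}
We treat only the algebraic case. Our trivializations have algebraic leaves, but we do not show that they are semialgebraic or arc-analytic, as those of \cite{PP} are. The stratification of the source satisfies the conditions (a) and (a$_f$). We do not claim Whitney's condition (b) for it.

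\subsection*{Notation and terminology}
We write $\K$ for $\R$ or $\C$. Varieties are complex and quasi-projective. \emph{In the real case} all data are invariant under complex conjugation, and we require all the maps constructed to commute with it. They then restrict to the real points. The ball of radius $\ep$ about $0$ in $\C^m$ is $B_\ep$, and $B=B_1$. A holomorphic map defined on such a ball is called a \emph{disc}, whatever $m$ is. We put $V=\C^N$, $N=n+1\ge2$, and give $\proj^n=\proj(V)$ the Fubini--Study distance. Subsets of $\proj^n$ are identified with their cones in $V$.

\part{Wings and skeleta.}

\section{Nash discs of bounded degree}

A meromorphic function $g$ on a ball is \emph{Nash of degree at most $\delta$} if $Q(t,g(t))\equiv0$ for a nonzero polynomial $Q$ of degree at most $\delta$. For a disc in an embedded variety we ask this of its affine coordinates, or of the ratios of its homogeneous coordinates. We use two standard facts. In both, the resulting bound depends only on the given degrees and the dimensions.

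\begin{enumerate}
\item[(N1)] Suppose that $z(t)$ is holomorphic and is, for general $t$, an isolated solution of a system of polynomial equations of bounded degree whose coefficients are Nash of bounded degree. Then $z$ is Nash of bounded degree.
\item[(N2)] For holomorphic functions, bounded degree is preserved by locally uniform limits, affine changes of variables, and restriction to affine subspaces.
\end{enumerate}

The first follows from B\'ezout's inequality. It covers sums, products, quotients, roots of polynomials, and composition with a fixed regular function. For limits, normalize $Q$ and extract a convergent subsequence. The claim on restrictions is clear for a general subspace and follows for every subspace by a limit.

\subsection{Harnack inequality}
The next lemma is a weak form of Cartwright's theorem on multivalent functions, see \cite{hayman}.

\begin{lem}\label{harnack}
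If $g$ is holomorphic, nowhere zero, and Nash of degree at most $\delta$ on $B$, then
\[
|g(t)-g(0)|\le C|t|\,|g(0)|\qquad\text{for } |t|\le1/2,
\]
where $C$ depends only on $\delta$.
\end{lem}

\begin{proof}
By (N2) we may assume that $m=1$, that $g(0)=1$, and that $g$ is not constant. Then $g$ takes each value at most $\delta$ times. Let $h^{\delta+1}=g$ and $h(0)=1$. The function $h$ omits $0$ and at least one of the $\delta+1$ numbers $2\zeta$ with $\zeta^{\delta+1}=1$. Schottky's theorem bounds $h$ on $|t|\le1/2$ by an absolute constant. Now apply Schwarz's lemma to $g-1$.
\end{proof}

\subsection{Lifting one disc}
We say that a finite set of functions has \emph{constant zero pattern} along a disc if each of them vanishes on it either identically or nowhere.

\begin{lem}[Wing Lemma]\label{wing}
Let $A$ be an irreducible affine variety and let $\mathcal Q\subset\C[A][x_1,\dots,x_N]$ be finite. There is a nonzero $g\in\C[A]$ with the following property. For all $m,\delta$ there are $\ep,\delta'$ such that, for every Nash disc $a:B\to A\setminus V(g)$ of degree at most $\delta$ and every $x\in\C^N$, there is a Nash disc $x(t)$ on $B_\ep$, of degree at most $\delta'$, such that $x(0)=x$ and $\mathcal Q$ has constant zero pattern along $(a(t),x(t))$.

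If $\C[A]$ is graded and the elements of $\mathcal Q$ are homogeneous, with $\deg x_i=1$, then $g$ can be chosen homogeneous.
\end{lem}

\begin{proof}
We use induction on $N$. For $N=0$ take the product of the nonzero elements of $\mathcal Q$.

For $N>0$, regard the elements of $\mathcal Q$ as polynomials in $x_N$. Let $\mathcal Q'$ consist of their coefficients and of the principal subresultant coefficients of $(F,\partial F/\partial x_N)$, where $F$ runs over all products of truncations of distinct elements of $\mathcal Q$. These are homogeneous in the graded case. Their zero pattern determines the degree of each $Q\in\mathcal Q$, and the number of distinct roots of the product of those $Q$ that do not vanish identically in $x_N$, see \cite[Chapter 4]{BPR}.

Apply the inductive assumption to $\mathcal Q'$ and $x'=(x_1,\dots,x_{N-1})$. Along $(a(t),x'(t))$ the above degrees and the number of roots are constant. Hence the distinct roots $\xi_1(t),\dots,\xi_k(t)$ are holomorphic, are Nash of bounded degree, and have constant multiplicities in each $Q$. If there are no roots, keep $x_N$ constant. Otherwise let $\xi_1(0)$ be a root nearest to $x_N$, and put
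\[
x_N(t)=x_N+\xi_1(t)-\xi_1(0).
\]
Then $x_N(t)-\xi_1(t)$ is constant. For $l\ne1$ we have $0<|\xi_1(0)-\xi_l(0)|\le2|x_N-\xi_l(0)|$. Lemma \ref{harnack}, applied to $\xi_1-\xi_l$, gives
\[
|x_N(t)-\xi_l(t)-(x_N-\xi_l(0))|\le C|t|\,|x_N-\xi_l(0)|.
\]
So $x_N(t)\neq\xi_l(t)$ on a ball of uniform radius.
\end{proof}

\subsection{Regular projections}
Let $0<j<N$. A $j$-dimensional submanifold $M\subset V$ is \emph{transverse} to a linear subspace $\Lambda$ of codimension $j$ if $T_zM\cap\Lambda=0$ for all $z\in M$. We say that $M$ \emph{contains a graph of radius $r$ at $z$} if it contains a set
\[
\{z+w+g(w):\ w\in T_zM,\ |w|<r\},
\]
where $g$ is holomorphic with values in $(T_zM)^\perp$, $g(0)=0$, and $\|dg\|\le1/10$. The following lemma replaces Mostowski's theorem on regular projections.

\begin{lem}\label{graph}
There are $\eta,c>0$, depending only on $N$, with the following property. Let $\Pi$ be an $\eta$-dense subset of the Grassmannian of subspaces of codimension $j$. If $M\ni x$ is a closed $j$-dimensional complex submanifold of the ball $B(x,r)\subset V$, transverse to every $\Lambda\in\Pi$, then $M$ contains a graph of radius $cr$ at $x$.
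\end{lem}

\begin{proof}
Let $\kappa(z)$ be the maximum of $|\mathrm{II}_z(e,e)|$ over unit tangent vectors $e$, where $\mathrm{II}$ is the second fundamental form. Recall that if $M$ is closed in $B(z,\rho)$ and $\kappa\le1/\rho$ there, then $M$ contains a graph of radius $c_1\rho$ at $z$, with $c_1=c_1(N)$.

Let $\mu$ be the maximum of $\kappa(z)(r/2-|z-x|)$ on $M\cap\overline B(x,r/2)$. If $\mu\le2$, then $\kappa\le8/r$ on $B(x,r/4)$ and we are done.

Suppose that $\mu>2$ is attained at $z$, and rescale so that $\kappa(z)=1$. Then $\kappa\le2$ on $B(z,1)$, so $M$ contains a graph $v=g(w)$ of radius $c_1/2$ at $z$. Choose orthonormal coordinates $w,v$ such that $|\partial^2g_1/\partial w_1^2(0)|=1$. The Jacobian of $\pi_0=(v_1,w_2,\dots,w_j)$ on the graph is $J_0=\partial g_1/\partial w_1$. On the $w_1$-axis, $J_0$ is bounded by $1/10$, vanishes at $0$, and has derivative of modulus $1$ there. Hence $|J_0|\ge c_3$ on a circle $|w_1|=c_2$, where $c_2,c_3>0$ depend only on $N$. By Rouch\'e's theorem, the Jacobian of every linear map $\pi$ within a fixed distance of $\pi_0$ also has a zero. If $\eta$ is small, some $\Lambda\in\Pi$ is the kernel of such a $\pi$. This contradicts transversality.
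\end{proof}

We fix $\eta$ so small that, in addition, the Pl\"ucker vectors of any $\eta$-dense set span $\bigwedge^{N-j}V$.

\section{Skeleta of a projective morphism}\label{skeleta}

Let $Y$ be an irreducible variety and let $\mathcal X$ be a finite family of algebraic subsets of $Y\times\proj^n$. A morphism $X\to Y$ with $X\subset\proj^n$ is represented by its graph. Choose bihomogeneous polynomials $G_1,\dots,G_r$, $r\ge1$, such that each $X\in\mathcal X$ is the common zero set of some of them. We may assume that each $G_l(y,x)$ has positive degree in $x$ and does not vanish identically on $Y\times V$. Put
\[
E_l=\{y\in Y:\ G_l(y,\cdot)\equiv0\}.
\]

\subsection{Construction over the general point}

\begin{prop}\label{construction}
There are a nonsingular affine open dense $Y^\circ\subset Y\setminus\bigcup E_l$ and closed conic subvarieties
\[
Y^\circ\times V=Z^N\supset Z^{N-1}\supset\dots\supset Z^0=Y^\circ\times\{0\}\supset Z^{-1}=\emptyset
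\]
with the following properties, where $S^j=Z^j\setminus Z^{j-1}$.
\begin{enumerate}
\item[(S1)] $Z^{N-1}$ is the union of the hypersurfaces $H_l=V(G_l)\subset Y^\circ\times V$. The fibers of $Z^j$ have dimension $j$. The projectivizations of all $Z^j$ and $H_l$ are flat over $Y^\circ$.
\item[(S2)] $S^j$ is nonsingular and submersive over $Y^\circ$. For $0<j<N$ its fibers are transverse to all members of a finite $\eta$-dense set $\Pi_j$.
\item[(S3)] Let $(y(t),a(t))$, $t\in B$, be a Nash disc of degree at most $\delta$ in $S^i$, $i<N$, and let $x\in V$. There is a Nash disc $x(t)$ on $B_\ep$, of degree at most $\delta'$, with $x(0)=x$, such that
\begin{equation}\label{companion}
|x(t)-a(t)-(x-a(0))|\le C|t|\,|x-a(0)|.
\end{equation}
For every $k\ge i$, the disc $(y(t),x(t))$ is contained in $Z^k$ or disjoint from it. The constants $\ep,\delta',C$ depend on the given disc only through $m$ and $\delta$, and do not depend on $x$.
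\end{enumerate}
\end{prop}

\begin{proof}
We define $Z^j$ by descending induction, shrinking $Y^\circ$ as we go. Suppose that $Z^j$ is defined, $1\le j<N$, and that each of its components dominates $Y^\circ$ with relative dimension $j$. A general subspace of codimension $j$ is transverse to the fibers at the general point of each component. Choose $\Pi_j$ among such subspaces.

Let $A\ni(y,a)$ be a component of $Z^j$. Apply Lemma \ref{wing} to the set formed by the differences $x_l-a_l$ and by homogeneous equations of the conditions $(y,x)\in Z^k$, $k\ge j$. This gives a nonzero homogeneous $g_A\in\C[A]$. Let $D\subset Z^j$ be the union of all $V(g_A)$ and of the locus where $Z^j$ is not smooth over $Y^\circ$ or has a fiber not transverse to a member of $\Pi_j$. Then $D$ is closed, conic and nowhere dense. Choose a homogeneous $F\in\C[Y^\circ][x]$ of positive degree that vanishes on $D$ and on no component of $Z^j$. Put $Z^{j-1}=Z^j\cap V(F)$, and shrink $Y^\circ$ to remove its non-dominant components. For $j=1$ this leaves the zero section.

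Finally apply Lemma \ref{wing} in the same way to $A=Z^0$, remove $V(g_A)$ from $Y^\circ$, and shrink once more by generic flatness.

A disc in $S^i$ lies in one component $A$ and avoids $V(g_A)$. Lemma \ref{wing} provides $x(t)$, and Lemma \ref{harnack}, applied to each $x_l(t)-a_l(t)$, gives \eqref{companion}.
\end{proof}

\begin{lem}\label{planes}
Along a Nash disc $(y(t),x(t))$ of bounded degree in $S^j$, the angle between $T_{x(t)}S^j_{y(t)}$ and $T_{x(0)}S^j_{y(0)}$ is at most $C|t|$, with $C$ uniform.
\end{lem}

\begin{proof}
Let $0<j<N$ and let $\omega$ be a Pl\"ucker vector of the tangent space to the fiber. Each $\Lambda\in\Pi_j$ defines a linear form in $\omega$, and these forms span the dual space. Fix $\Lambda_0\in\Pi_j$. By (S2), the ratios $\Lambda(\omega)/\Lambda_0(\omega)$ are regular functions without zeros on $S^j$. Apply Lemma \ref{harnack} to them.
\end{proof}

\subsection{Blowing up the target}\label{flatten}
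By (S1), the projectivizations of the $Z^j$ and $H_l$ define a morphism from $Y^\circ$ to a product of Hilbert schemes. Let $Y'$ be the closure of its graph. The projection $\sigma:Y'\to Y$ is projective and birational, hence a blowing-up. If $Y$ is normal, it is an isomorphism outside a set of codimension two. Put
\[
\Delta=Y'\setminus Y^\circ,\qquad E_l'=\sigma^{-1}(E_l)\subset\Delta,\qquad X'=X\times_YY'.
\]

From now on $Z^j$ and $H_l$ denote the closures in $Y'\times V$, and $S^j=Z^j\setminus Z^{j-1}$. The projectivized closures are the supports of flat families. Flat maps are open \cite[Chapter 3]{fischer}, and these are also proper. Therefore:
\begin{enumerate}
\item[(F)] For all $y\in Y'$ we have $\dim Z^j_y=j$. The sets $\proj Z^j_y$, $j\ge1$, and $\proj H_{l,y}$ depend continuously on $y$ in the Hausdorff metric.
\end{enumerate}
For $y\notin E'_l$, continuity shows that $H_{l,y}$ is the zero set of $G_l(\sigma(y),\cdot)$. Thus, if $X$ is defined by the $G_l$, $l\in I$, then
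\begin{equation}\label{total}
X'_y=\bigcap_{l\in I,\ y\notin E'_l}H_{l,y}.
\end{equation}

In the real case we take the $G_l$ and $Y^\circ$ real and replace each $F$ by $F\overline F$. Then $Y'$ and all $Z^j$ are real.

\part{Holomorphic motions of the fibers.}

\section{The lifting theorem}

We keep the notation of Section \ref{skeleta}.

\begin{defi}
An \emph{admissible family of discs} is a continuous map
\[
K\times B\to Y',\qquad (s,t)\mapsto b_s(t),
\]
where $K$ is homeomorphic to a compact subset of a Euclidean space, such that:
\begin{enumerate}
\item for $s$ in a dense subset $K^\circ\subset K$, the maps $b_s$ are Nash discs in $Y^\circ$ of uniformly bounded degree;
\item each $b_s(B)$ is either contained in or disjoint from each $E'_l$.
\end{enumerate}
\end{defi}

\begin{defi}
A \emph{motion} is a family of maps $\Phi_{s,t}:V\to V$, $(s,t)\in K\times B_\ep$, continuous in $(s,t,x)$, such that:
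\begin{enumerate}
\item $\Phi_{s,t}(\lambda x)=\lambda\Phi_{s,t}(x)$ for $\lambda\in\C$;
\item the \emph{leaves} $t\mapsto\Phi_{s,t}(x)$ are Nash discs of uniformly bounded degree;
\item $\Lip(\Phi_{s,t}-\id)\le C|t|$, with $C$ independent of $s$.
\end{enumerate}
The motion \emph{carries} $Z\subset Y'\times V$ if $\Phi_{s,t}(Z_{b_s(0)})=Z_{b_s(t)}$ for all $s,t$.
\end{defi}

We always shrink $\ep$ so that $C\ep\le1/4$. Then $\Phi_{s,0}=\id$, and $\Phi_{s,t}$ is a homeomorphism of $V$. It induces a homeomorphism of $\proj^n$, denoted by the same symbol, which changes distances by a factor at most $1+C'|t|$. In the real case $K$ has an involution compatible with conjugation.

\begin{thm}\label{lifting}
For every admissible family of discs there is a motion that carries all $Z^j$ and all $X'$, $X\in\mathcal X$.
\end{thm}

The theorem follows by induction from the next proposition.

\begin{prop}\label{step}
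Let $1\le j<N$ and let $\Psi$ be a motion that carries $Z^0,\dots,Z^{j-1}$. After shrinking $\ep$, there is a motion $\Phi$ that carries $Z^j$ and equals $\Psi$ on $Z^{j-1}_{b_s(0)}$ for every $s$. Moreover, for every $s\in K$ and $x\in S^j_{b_s(0)}$:
\begin{enumerate}
\item[(i)] near $(0,x)$, the set $\{(t,z):z\in Z^j_{b_s(t)}\}$ is a complex manifold of dimension $m+j$, submersive over $B$;
\item[(ii)] $\Phi_{s,t}(x)-\Psi_{s,t}(x)$ is orthogonal to $T_xS^j_{b_s(0)}$.
\end{enumerate}
\end{prop}

\begin{rem} Strategy of proof.
For $s\in K^\circ$, condition (ii) defines the leaf through $x$ as a germ. We show that it extends to a ball of uniform radius and is Lipschitz in $x$. We then extend the construction by continuity to all $s$, and by interpolation to all $x$.
\end{rem}

\subsection{Proof of Proposition \ref{step}}
All constants and degree bounds below are independent of $s$ and of the points considered. When $s$ is fixed we omit it and write
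\[
Z_t=Z^j_{b_s(t)},\qquad W_t=Z^{j-1}_{b_s(t)},\qquad S_t=Z_t\setminus W_t .
\]
In Steps 1--3 we assume that $s\in K^\circ$.

\medskip\noindent\emph{Step 1. A chart of uniform size.}
Let $x\in S_0$, $d=d(x)=\dist(x,W_0)$ and $T=T_xS_0$. Let $P$ be the orthogonal projection onto $T$, and let $D(r)$ be the ball of radius $r$ in $\C^m\times T$. We construct a Nash map $\gamma=\gamma_x:D(\ep_1)\to V$ of bounded degree such that $\gamma(t,w)\in S_t$ and
\begin{equation}\label{chart}
P(\gamma(t,w)-\Psi_t(x))=d\,w,\qquad|\gamma(t,w)-\Psi_t(x)|\le Cd\,|(t,w)|.
\end{equation}

Let $a\in W_0$ be a point nearest to $x$. It lies in a fiber of some $S^i$, $i<j$. Since $\Psi$ carries $Z^i$ and $Z^{i-1}$, the disc $(b_s(t),\Psi_t(a))$ lies in $S^i$. Property (S3) gives a Nash disc $x(t)\in Z_t$ through $x$. By \eqref{companion} and the Lipschitz bound on $\Psi$,
\begin{equation}\label{near}
|x(t)-\Psi_t(x)|\le Cd\,|t|.
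\end{equation}
Since $W_t=\Psi_t(W_0)$, we have $\dist(\Psi_t(x),W_t)\ge3d/4$. Hence $\dist(x(t),W_t)\ge d/2$ for $t$ uniformly small. By Lemma \ref{graph}, $S_t$ contains a graph of radius $cd/2$ at $x(t)$. By Lemma \ref{planes}, its tangent space at $x(t)$ is within $C|t|$ of $T$. So, for $t$ uniformly small, $P$ is injective on this graph, its inverse is $2$-Lipschitz, and its image contains the ball of radius $cd/4$ about $Px(t)$. Let $\gamma(t,w)$ be the point of the graph over $P\Psi_t(x)+dw$. By \eqref{near} it is defined on a uniform ball $D(\ep_1)$ and satisfies \eqref{chart}.

The set $\{(t,z):z\in S_t\}$ is a manifold by (S2), and $(t,z)\mapsto(t,Pz)$ is a local biholomorphism along the graphs. The point $\gamma(t,w)$ is the end of the lift, starting at $x(t)$, of a segment that depends continuously on $(t,w)$. Therefore $\gamma$ is continuous, hence holomorphic. Its degree is bounded by (N1). Note that $\gamma(0,0)=x$ and $\partial_w\gamma(0,0)=d\cdot\id_T$.

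\medskip\noindent\emph{Step 2. Nearby sheets.}
Apply (S3) to the disc $(b_s(t),\gamma(t,w))$ in $S^j$, centered at a point $(t_1,w_1)$ near the origin. We obtain a uniform $\ep_2<\ep_1/8$ with the following property. Let $(t_1,w_1)\in D(4\ep_2)$, $z\in Z_{t_1}$ and $e=z-\gamma(t_1,w_1)$. Then there is a holomorphic map $\tilde\gamma$ on $D(4\ep_2)$ such that
\begin{equation}\label{sheet}
\tilde\gamma(t_1,w_1)=z,\qquad\tilde\gamma(t,w)\in Z_t,\qquad|\tilde\gamma-\gamma-e|\le|e|/4.
\end{equation}

\medskip\noindent\emph{Step 3. The Lipschitz estimate.}
For $|t|<\ep_2$ put $\Phi_t(x)=\gamma_x(t,0)$ if $x\in S_0$, and $\Phi_t=\Psi_t$ on $W_0$. Then
\begin{equation}\label{small}
|\Phi_t(x)-\Psi_t(x)|\le C\,d(x).
\end{equation}
By the implicit function theorem, $\Phi_t(x)$ is the only germ of a disc through $x\in S_0$ that lies in $Z_t$ and satisfies (ii). In particular $\Phi_t$ is homogeneous. We claim that
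\begin{equation}\label{lip}
|\Phi_t(x)-\Phi_t(x')|\le C|x-x'|\qquad(x,x'\in Z_0).
\end{equation}

Assume that $d=d(x)\ge d(x')$, and put $e=x'-x$. Let $\theta>0$ be a small constant, fixed below. If $|e|\ge\theta d$, then \eqref{lip} follows from \eqref{small}.

Let $|e|<\theta d$, so that $x'\in S_0$. Take $\tilde\gamma$ from Step 2, with $(t_1,w_1)=0$ and $z=x'$. By Cauchy's estimates, $\|\partial_w\tilde\gamma(0,0)-d\cdot\id_T\|\le C|e|$. So the orthogonal projection $P'$ onto $T_{x'}S_0$ satisfies $\|P'-P\|\le C|e|/d$, and $P$ is injective on the image of $P'$ if $\theta$ is small. By \eqref{chart},
\[
PP'(\tilde\gamma(t,w)-\Psi_t(x'))=d\,w+R(t,w),
\]
where
\[
R=P(\tilde\gamma-\gamma)-P(\Psi_t(x')-\Psi_t(x))+P(P'-P)(\tilde\gamma-\Psi_t(x')).
\]
Each of the three terms is at most $C|e|$ on $D(4\ep_2)$. If $\theta$ is small, Cauchy's estimates show that $w\mapsto-R(t,w)/d$ is a contraction of $\{|w|\le\ep_2\}$. Its fixed point $w(t)$ is holomorphic, $w(0)=0$, and $|w(t)|\le C|e|/d$. By uniqueness, $\Phi_t(x')=\tilde\gamma(t,w(t))$. Therefore
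\[
|\Phi_t(x')-\Phi_t(x)|\le\tfrac54|e|+|\gamma(t,w(t))-\gamma(t,0)|\le C|e|.
\]

\medskip\noindent\emph{Step 4. Continuity across the special fibers.}
Let $\mathcal Z=\{(s,x):s\in K,\ x\in Z^j_{b_s(0)}\}$. By (F), its part over $K^\circ$ is dense. Let $(s_k,x_k)$ be a sequence in this part that tends to $(s,x)\in\mathcal Z$. We show that $\Phi_{s_k,t}(x_k)$ converges, locally uniformly on $B_{\ep_2}$, to a limit that depends only on $(s,x)$. Then $\Phi$ extends continuously to $\mathcal Z$. The extension is homogeneous and satisfies \eqref{small} and \eqref{lip}, and its leaves have bounded degree by (N2).

Now $Z_t$, $W_t$, $\Psi_t$ and $d$ refer to the limit $(s,x)$. By (F), $d(x_k)\to d$. If $d=0$, the limit is $\Psi_t(x)$ by \eqref{small}.

Let $d>0$. Along a subsequence, the tangent spaces at $x_k$ tend to a subspace $T$. Identify them with $T$ by unitary maps that tend to the identity. By Montel's theorem we may assume that $\gamma_{x_k}\to\gamma$. The limit satisfies \eqref{chart}, $\gamma(t,w)\in Z_t$, and $\partial_w\gamma(0,0)=d\cdot\id_T$. We claim that near $(0,x)$
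\begin{equation}\label{claim}
\{(t,z):z\in Z_t\}=\{(t,\gamma(t,w))\}.
\end{equation}
This claim gives (i) and (ii), with $T=T_xZ_0$. It also shows that $\gamma(t,0)$ is determined by (ii), so that the limit does not depend on the subsequence.

Suppose that \eqref{claim} fails. Then there are points $(t_i,z_i)\to(0,x)$, with $z_i\in Z_{t_i}$, outside the right-hand side. Define $w_i$ by $d\,w_i=P(z_i-\Psi_{t_i}(x))$. The vectors $e_i=z_i-\gamma(t_i,w_i)$ are nonzero, orthogonal to $T$, and tend to $0$. By (F), each $z_i$ is a limit of points of $Z^j_{b_{s_k}(t_i)}$ as $k\to\infty$. Apply Step 2 to these points and pass to a limit in $k$. For $i$ large we get holomorphic maps $\tilde\gamma_i$ on $D(4\ep_2)$ with
\[
\tilde\gamma_i(0,w)\in Z_0,\qquad|\tilde\gamma_i-\gamma-e_i|\le|e_i|/4.
\]

Since $\dim Z_0=j$, there is a linear projection $\pi:V\to T$ with $\|\pi-P\|\le1/10$ such that $Z_0\cap(x+\ker\pi)$ is finite. On the ball $d|w|\le|e_i|/2$ we have
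\[
\gamma(0,w)-x=d\,w+o(|e_i|),\qquad|\pi(\tilde\gamma_i-\gamma)|\le\bigl(\tfrac1{10}+\tfrac{11}{40}\bigr)|e_i|=\tfrac38|e_i|.
\]
By Brouwer's theorem, for $i$ large this ball contains a point $w$ with $\pi(\tilde\gamma_i(0,w)-x)=0$. At this point
\[
\bigl(\tfrac34-\tfrac12-o(1)\bigr)|e_i|\le|\tilde\gamma_i(0,w)-x|\le2|e_i|.
\]
So $x$ is not isolated in $Z_0\cap(x+\ker\pi)$. This contradiction proves \eqref{claim}.

\medskip\noindent\emph{Step 5. Extension to the ambient space.}
Let $\mathcal E$ be the Banach space of bounded holomorphic maps $B_{\ep_2/2}\to\End V$ that vanish at $0$. For $(s,x)\in\mathcal Z$ with $|x|=1$, define $A(s,[x])\in\mathcal E$ by
\[
A(s,[x])(t)\,v=\langle v,x\rangle\,(\Phi_{s,t}(x)-x),
\]
where the Hermitian product is linear in $v$. By homogeneity this depends only on $[x]\in\proj^n$. It is continuous, and it is uniformly Lipschitz in $[x]$ by \eqref{lip}. Extend $A$ to $K\times\proj^n$ by Lemma \ref{interpolation}, and put
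\[
\Phi_{s,t}(x)=x+A(s,[x])(t)\,x\qquad(x\in V\setminus\{0\}),\qquad\Phi_{s,t}(0)=0.
\]
Each value of the extension is a linear combination of boundedly many original values, so the leaves have bounded degree. Schwarz's lemma gives $\Lip(\Phi_{s,t}-\id)\le C|t|$. Thus $\Phi$ is a motion.

In the real case, $\Phi$ commutes with conjugation on $\mathcal Z$ by (ii). We replace the extension of $A$ by its average with its conjugate.

\medskip\noindent\emph{Step 6. The motion carries $Z^j$.}
Let $s\in K^\circ$. The homeomorphism $(t,x)\mapsto(t,\Phi_t(x))$ of $B_\ep\times V$ sends $W_0$ onto $W_t$ and $Z_0$ into $Z_t$. So it sends $B_\ep\times S_0$ onto a closed subset of the manifold $\Sigma=\{(t,z):t\in B_\ep,\ z\in S_t\}$. This subset is open by invariance of domain.

Apply (S3) with $i=0$ to $b_s$, centered at $t_1\in B_\ep$. If $\ep$ is uniformly small, it shows that each $(t_1,z)\in\Sigma$ lies on a section of $\Sigma$ over all of $B_\ep$. So every component of $\Sigma$ meets $\{t=0\}$, and $\Phi_t(Z_0)=Z_t$. For $s\notin K^\circ$ this equality follows by a limit, using (F). This ends the proof. \qed

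\subsection{Proof of Theorem \ref{lifting}}
The identity carries $Z^0$. Apply Proposition \ref{step} for $j=1,\dots,N-1$. Over $Y^\circ$, the set $H_l\cap S^{N-1}$ is open and closed in $S^{N-1}$, and it is dense in every fiber of $H_l$. Since leaves are connected, the final motion carries $H_l$ for $s\in K^\circ$. By (F) it does so for all $s$. By \eqref{total} and condition (2) of admissibility, it carries every $X'$. \qed

\part{Applications.}

\section{Generic triviality of families of morphisms}

\begin{thm}\label{generic}
Let $T$ be an irreducible variety, let $Y\subset T\times\proj^M$ be a closed irreducible subvariety that dominates $T$, and let $\mathcal X$ be a finite family of algebraic subsets of $Y\times\proj^n$. There are a blowing-up $\sigma:Y'\to Y$ and a Zariski open dense $T^\circ\subset T$ with the following property. Every $t_0\in T^\circ$ has a neighborhood $U$ with homeomorphisms over $U$
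\begin{gather*}
\psi:U\times Y'_{t_0}\to Y'_U,\qquad\phi:U\times Y'_{t_0}\times\proj^n\to Y'_U\times\proj^n,\\
\phi(t,y,x)=(\psi(t,y),\Phi_{y,t}(x)),
\end{gather*}
such that:
\begin{enumerate}
\item $\psi$ and $\phi$ are holomorphic in $t$ and are the identity for $t=t_0$;
\item $\phi(U\times X'_{t_0})=X'_U$ for every $X\in\mathcal X$;
\item $\psi$ is bi-Lipschitz;
\item $\Phi_{y,t}$ and its inverse have Lipschitz constants at most $1+C|t-t_0|$, with $C$ independent of $y\in Y'_{t_0}$.
\end{enumerate}
In the real case, for $t_0$ real, $\psi$ and $\phi$ commute with conjugation.
\end{thm}

\begin{proof}
Take $Y'$ from Subsection \ref{flatten} and embed it in some $T\times\proj^{M'}$. Apply Section \ref{skeleta} a second time, to the base $T$ and the subsets $Y'$, $\Delta$, $E'_l$. This gives $T^\circ$. Shrink it so that $\Delta_t$ is nowhere dense in $Y'_t$ for all $t\in T^\circ$.

A Nash chart $B\to T^\circ$ centered at $t_0$ is an admissible family with $K$ a point. Theorem \ref{lifting} gives a motion of $\proj^{M'}$, whose restriction to $Y'_{t_0}$ defines $\psi$. It is Lipschitz in $t$ on a smaller ball by Cauchy's estimates, hence bi-Lipschitz.

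The leaves $b_y(t)=\psi(t,y)$, $y\in K=Y'_{t_0}$, are Nash of bounded degree. Each is contained in or disjoint from each of the sets $\Delta$ and $E'_l$. After rescaling $t$, they form an admissible family with $K^\circ=K\setminus\Delta$. A second application of Theorem \ref{lifting} gives $\Phi$.
\end{proof}

\section{Stratifications and Whitney fibering for morphisms}

Let $f:Y'\times\proj^n\to Y'$ be the projection. Suppose that both spaces are stratified and that $f$ maps each stratum $S$ submersively to a stratum $R$. Let $p\in S$ and $y=f(p)$. Let $N_R$ be the intersection of $Y'$ with a small transversal slice to $R$ at $y$ in the ambient projective space. Let $N_S=N_R\times N_0$, where $N_0\subset\proj^n$ is a small transversal slice to the fiber $S_y$ at $p$.

\begin{defi}\label{fibration}
A \emph{Whitney fibration of $f$ at $p$} is a pair of homeomorphisms
\[
\psi:R_0\times N_R\to U_R,\qquad\phi:S_0\times N_S\to U_S
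\]
onto neighborhoods of $y$ and $p$, where $R_0\subset R$ and $S_0\subset S$ are neighborhoods of $y$ and $p$, such that:
\begin{enumerate}
\item both maps are holomorphic embeddings in the first variable, and each leaf lies in a stratum;
\item $\phi(p',p)=p'$ and $\phi(p,q)=q$, and similarly for $\psi$;
\item $f\circ\phi=\psi\circ(f\times f)$.
\end{enumerate}
It is \emph{Lipschitz} if $\psi$ is bi-Lipschitz and the restrictions of $\phi$ to the fibers of $f\times f$ are bi-Lipschitz with a common constant.
\end{defi}

\begin{thm}\label{fibering}
Let $Y$ be an irreducible projective variety and let $\mathcal X$ be a finite family of algebraic subsets of $Y\times\proj^n$. There are a blowing-up $Y'\to Y$ and algebraic stratifications of $Y'$ and $Y'\times\proj^n$ such that every $X'$, $X\in\mathcal X$, is a union of strata and $f$ has a Lipschitz Whitney fibration at every point. In the real case the fibrations at real points commute with conjugation.
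\end{thm}

\subsection{Moving along the fibers}
Consider an admissible family, a parameter $s_0\in K$, and a unit vector $x_0\in S^j_{b_{s_0}(0)}$, $1\le j\le N$. By Proposition \ref{step}(i), this fiber of $S^j$ is nonsingular at $x_0$. Its tangent space $T$ contains $x_0$. Use $x_0^\perp$ as an affine chart of $\proj^n$ centered at $[x_0]$, and write
\[
x_0^\perp=T_0\oplus T^\perp,\qquad T_0=T\cap x_0^\perp .
\]
Add a parameter $u\in T_0$ to $t$, and let the discs $b_s$ be independent of $u$.

\begin{lem}\label{vertical}
After shrinking $K$ around $s_0$, there is a motion $\Phi_{s,t,u}$ that carries all $Z^k$ and all $X'$, such that
\[
(s,t,u,q)\mapsto(s,t,\Phi_{s,t,u}(q)),\qquad q\in T^\perp,
\]
is an open embedding near $(s_0,0,0,0)$. It is bi-Lipschitz in $(u,q)$, uniformly in $(s,t)$.
\end{lem}

\begin{proof}
Let $\Psi_{s,t}$ be a motion that carries $Z^0,\dots,Z^{j-1}$. Replace $K$ by the closure of a small open neighborhood of $s_0$. Choose a Lipschitz function $\chi$ on $\proj^n$ that equals $1$ near $[x_0]$ and vanishes on all $\proj Z^{j-1}_{b_s(0)}$. Then
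\[
\Psi_{s,t}(x)+\chi([x])\langle x,x_0\rangle u
\]
is a motion with parameters $(t,u)$ that carries $Z^0,\dots,Z^{j-1}$. Starting from it, apply Proposition \ref{step} in the dimensions $j,\dots,N-1$. As in the proof of Theorem \ref{lifting}, the result $\Phi$ carries all $Z^k$ and all $X'$. In the real case we take $x_0$ real and $\chi$ invariant.

By (i) and (ii), or directly if $j=N$, we have $\Phi_{s_0,0,u}(x_0)=x_0+u+O(|u|^2)$. In the affine chart consider the difference $\Phi_{s,t,u}(q)-(u+q)$. Its Lipschitz constant in $q$ is at most $C|(t,u)|$. Its derivative in $u$ is continuous by Cauchy's formula and vanishes at $(s_0,0,0,0)$. Near that point the difference is therefore $\frac12$-Lipschitz in $(u,q)$, and it is continuous in $(s,t)$. The contraction principle gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{fibering}}
Take $Y'\subset\proj^{M'}$ from Subsection \ref{flatten}. Apply Section \ref{skeleta} and Lemma \ref{vertical}, with the base a point, to the subsets $Y'$, $\Delta$, $E'_l$ of $\proj^{M'}$. The connected components of the differences of consecutive skeleta stratify $\proj^{M'}$. The lemma gives at every point a bi-Lipschitz product structure along the stratum, with Nash leaves of bounded degree, that preserves these subsets. In particular they are unions of strata. We restrict this stratification to $Y'$.

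Let $y\in R$, and write the product structure as $\psi(t,s)$, $s\in N_R$, where $t\in B$ is a chart of $R$. The set $\Delta\cap N_R$ is nowhere dense in $N_R$, because $\Delta$ is nowhere dense in $Y'$ and is a union of leaves. Hence the discs $b_s=\psi(\cdot,s)$ form an admissible family, with $K$ the closure of a small open neighborhood of $y$ in $N_R$.

As strata of $Y'\times\proj^n$ take the connected components of the sets $\proj S^j\cap f^{-1}(R)$. By Proposition \ref{step}(i), applied with $s=y$, they are nonsingular and submersive over $R$. Let $p=(y,[x_0])$ lie in such a stratum $S$. With $\Phi$ from Lemma \ref{vertical}, put
\[
\phi(t,u;s,q)=(\psi(t,s),\Phi_{s,t,u}(q)).
\]
This is a homeomorphism onto a neighborhood of $p$, and it is uniformly bi-Lipschitz on the fibers. Its leaves are holomorphically embedded. They are connected, so each lies in a stratum. The leaf through $p$ has the dimension of $S$, so $(t,u)$ is a chart of $S$. In this chart $(\phi,\psi)$ satisfies Definition \ref{fibration}.

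Since $\phi$ preserves $X'$, the set $X'\cap S$ is open and closed in $S$. So $X'$ is a union of strata. Finally, every stratum that meets $U_S$ contains a leaf. Hence the union of the strata of dimension at most $k$ is closed. It is also constructible, so it is algebraic. \qed

\begin{rem}
By Cauchy's formula, $\partial\phi/\partial t$ and $\partial\phi/\partial u$ are continuous. Both are tangent to the strata, and the second is tangent to the fibers of $f$. So the stratification satisfies Whitney's condition (a) and Thom's condition (a$_f$).
\end{rem}

\subsection{An example}
Thom's condition alone does not give a Lipschitz Whitney fibration. In general one has to blow up further than in Sabbah's theorem.

\begin{example}
Let $y\in\C^2$ and $(x,z)\in\C\times\C^3$, and put
\[
X_0=\{z=0\},\qquad X_1=\{z=(y_1-xy_2,\ y_1^2,\ y_2^2)\}.
\]
These manifolds are submersive over $\C^2$ and meet along the line $L=\{y=0,\ z=0\}$. So $L$, $X_0\setminus L$, $X_1\setminus L$ form a Thom stratification of $X_0\cup X_1\to\C^2$.

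Suppose that some algebraic stratification compatible with $X_0$ and $X_1$ has Lipschitz Whitney fibrations over $\C^2$ itself. A general point $x_0\in L$ lies in a stratum that is open in $L$. Over $y=(x_0\tau,\tau)$, the points of $X_0$ and $X_1$ with $x=x_0$ are at distance $O(|\tau|^2)$. Translate both along their leaves by a fixed small $u\ne0$. The new points are still at distance $O(|\tau|^2)$, and their $x$-coordinates tend to $x_0+u$ as $\tau\to0$. But then their coordinates $z_1$ differ by at least $|u\tau|/2$, a contradiction.
\end{example}

\section{Functions and degenerations}

Call two function germs $f,g:(\K^n,0)\to(\K,0)$ \emph{level Lipschitz equivalent} if $g=f\circ h$, where $h$ is a homeomorphism germ of $(\K^n,0)$ whose restrictions to the levels of $g$ are bi-Lipschitz with a common constant.

\begin{thm}\label{functions}
The polynomials of degree at most $d$ that vanish at $0\in\K^n$ form finitely many level Lipschitz equivalence classes.
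\end{thm}

\begin{proof}
Let $T$ be an irreducible subvariety of the space of complex polynomials $f_t$ of this kind. If $\K=\R$, assume that its real points are Zariski dense. The $\K$-points of a variety have finitely many connected components. By Noetherian induction, it therefore suffices to show that the class of $f_t$ is locally constant on the $\K$-points of a Zariski open dense subset of $T$. We may assume that $T$ is nonsingular.

Let $Y=T\times\C$. Let $\mathcal X$ consist of $Y\times\{0\}$ and of the closure in $Y\times\proj^n$ of $\{(t,v,x):f_t(x)=v\}$. A subset of $Y$ of codimension two does not dominate $T$. So, after shrinking $T$, we have $Y'=Y$. Shrinking further, we may assume that $\Delta$ is contained in $T\times\{0\}$ near $T\times\{0\}$, and that each $E_l$ contains $T\times\{0\}$ or is disjoint from it.

Fix $t_0\in T$ and a small Nash chart at $t_0$. For $v$ in a small closed disc $K\subset\C$ about $0$, the maps $b_v(t)=(t,v)$ form an admissible family. With $\Phi$ from Theorem \ref{lifting}, put
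\[
h_t(x)=\Phi_{f_{t_0}(x),\,t}(x).
\]
Then $h_t$ is continuous, $h_t(0)=0$ and $f_t\circ h_t=f_{t_0}$. Its inverse is the continuous map $x\mapsto\Phi^{-1}_{f_t(x),\,t}(x)$. On the level $v$ it coincides with $\Phi_{v,t}$, which is bi-Lipschitz uniformly in $v$. In the real case $h_t$ preserves $\R^n$ for $t$ real.
\end{proof}

\begin{cor}\label{monodromy}
Let $X\subset Y\times\proj^n$ be algebraic, where $Y$ is a nonsingular complex curve, and let $v$ be an algebraic local coordinate centered at a point of $Y$. For small $v\neq0$, the geometric monodromy of the pair $(\proj^n,X_v)$ is represented by a homeomorphism $h_v$ whose bi-Lipschitz constant is bounded independently of $v$. The family $h_v$ extends continuously to $v=0$.
\end{cor}

\begin{proof}
Here $Y'=Y$. For $v$ in a small closed disc, the maps $b_v(t)=v(1+t)$ form an admissible family. Let $\Phi$ be given by Theorem \ref{lifting}. Choose $k\ge3$ so large that $\zeta=e^{2\pi i/k}$ satisfies $t=\zeta-1\in B_\ep$. Then
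\[
h_v=\Phi_{\zeta^{k-1}v,\,t}\circ\dots\circ\Phi_{\zeta v,\,t}\circ\Phi_{v,\,t}
\]
is the end of an ambient isotopy that trivializes $X$ along a polygon going once around $0$. The number of factors does not depend on $v$.
\end{proof}

\appendix
\renewcommand{\thesection}{\Roman{section}}
\section{Lipschitz interpolation with parameters.}

We combine Whitney's extension formula \cite{whitney34} in the fibers with Dugundji's \cite{dugundji} in the parameter.

\begin{lem}\label{interpolation}
Let $K$ be a compact subset of a Euclidean space. Let $Z\subset K\times\proj^n$ be closed, with nonempty fibers $Z_s$ that are continuous in the Hausdorff metric. Let $A$ be a continuous map from $Z$ to a Banach space that is $L$-Lipschitz on every fiber. Then $A$ has a continuous extension to $K\times\proj^n$ that is uniformly Lipschitz on the fibers. Each value of the extension is a convex combination of boundedly many values of $A$.
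\end{lem}

\begin{proof}
The function $\rho(s,x)=\dist(x,Z_s)$ is continuous. Let $r$ run over the integer powers of $2$. Choose partitions of unity as follows, all with multiplicity bounded independently of $r$:
\begin{enumerate}
\item $\{\beta_r\}$ on $(0,\infty)$, with $\beta_r$ supported in $[r/2,2r]$ and $C/r$-Lipschitz;
\item $\{\theta_{r,a}\}_a$ on $\proj^n$, consisting of $C/r$-Lipschitz functions with supports of diameter at most $r$;
\item $\{\kappa_{r,b}\}_b$ on $K$, with supports so small that
\[
\|A(s,p)-A(s',p')\|\le L\dist(p,p')+r
\]
for all $s,s'$ in one support and all $p\in Z_s$, $p'\in Z_{s'}$.
\end{enumerate}
The inequality in (3) holds for $s,s'$ sufficiently close, by compactness of $Z$. So a fine cubical grid gives the third partition.

The functions $\chi_\alpha(s,x)=\beta_r(\rho(s,x))\theta_{r,a}(x)\kappa_{r,b}(s)$, $\alpha=(r,a,b)$, form a locally finite partition of unity of bounded multiplicity on the complement of $Z$. For each nonzero $\chi_\alpha$, choose $(s_\alpha,x_\alpha)$ where it is positive, and a point $p_\alpha\in Z_{s_\alpha}$ nearest to $x_\alpha$. Off $Z$ put
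\[
A(s,x)=\sum_\alpha\chi_\alpha(s,x)A(s_\alpha,p_\alpha).
\]

Let $p\in Z_s$ be nearest to $x$. If $\chi_\alpha(s,x)>0$, then $\dist(p,p_\alpha)\le5r$, so $\|A(s_\alpha,p_\alpha)-A(s,p)\|\le(5L+1)r$. Hence
\[
\|A(s,x)-A(s,p)\|\le C\rho(s,x).
\]
This gives continuity along $Z$. It also gives the Lipschitz bound for pairs with $\dist(x,x')\ge\rho(s,x)/4$. For the other pairs write
\[
A(s,x)-A(s,x')=\sum_\alpha\bigl(\chi_\alpha(s,x)-\chi_\alpha(s,x')\bigr)\bigl(A(s_\alpha,p_\alpha)-A(s,p)\bigr).
\]
Boundedly many terms are nonzero. In each of them $r$ is comparable to $\rho(s,x)$, the first factor is at most $C\dist(x,x')/r$, and the second is at most $Cr$.
\end{proof}

\end{document}
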